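# Commuting varieties and Quot schemes of surfaces do not have rational singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** The scheme of pairs of commuting $d\times d$ matrices was recently shown to be normal and Cohen–Macaulay in characteristic zero. We prove that it does not have rational singularities for $d\ge 21$. For $d\ge22$ it is not Du Bois, and it is not $F$-injective in any positive characteristic. We also disprove, in every rank at least two, Stark's conjecture that Quot schemes of points on a smooth surface have rational singularities. By passing from a monomorphism of ideals to its cokernel, we show that two-step nested Hilbert schemes of a surface have exactly the singularities of commuting schemes. In characteristic zero we prove that these nested Hilbert schemes are normal and Cohen–Macaulay, that the isospectral commuting variety of $\mathfrak{gl}_d$ is normal, and that the commuting scheme has Cohen–Macaulay type the $d$-th Catalan number.

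## 1. Introduction

Let $k$ be an algebraically closed field, $R=k[x,y]$, and $S$ a smooth quasi-projective surface. We study the following schemes.

* The commuting scheme $C_d=\{(X,Y)\in\mathfrak{gl}_d^2: XY=YX\}$. It is the scheme of $R$-module structures on $k^d$.
* The isospectral commuting variety $\widehat C_d\subset C_d\times\mathbb A^{2d}$. It is the reduced scheme of commuting pairs together with an ordering of their joint eigenvalues.
* The scheme $\operatorname{Quot}^d_S(\mathcal E)$ of length $d$ quotients of a locally free sheaf $\mathcal E$ of rank $r$.
* The nested Hilbert scheme $S^{[n,m]}$ of pairs of subschemes $Z'\subset Z$ of lengths $n<m$.

### Previous results

The scheme $C_d$ is irreducible of dimension $d^2+d$ [MT]. In characteristic zero, Ginzburg [G] proved that the normalization of $(C_d)_{\rm red}$ is Cohen–Macaulay and that the normalization of $\widehat C_d$ is Gorenstein. The variety $\widehat C_d$ itself is normal over pairs with a cyclic vector, by Haiman [H1]. Its analogue for $\mathfrak{sp}_6$ is not normal (see [G, §1]). In September 2026, Sempliner and Yang [SY] proved that commuting schemes of reductive Lie algebras are normal and Cohen–Macaulay in characteristic zero and in large characteristic, which for $C_d$ means $p>d$.

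The stronger property of having rational singularities remained open. Stark [St, Conjecture 3.1] conjectured that $\operatorname{Quot}^d_S(\mathcal E)$ always has rational singularities. He proved this for $d=2$ and noted that it would follow from the same property of $C_d$. In positive characteristic, Kadyrsizova [Ka] proved that the commuting variety is $F$-pure for $d=3$.

The schemes $S^{[n,m]}$ are irreducible for a connected complex surface [GRS], and they are smooth for $m=n+1$. They have rational singularities for $n=1$ (Song [So]) and for $n=2$ (Ramkumar and Sammartano [RS]). The question of extending these results to arbitrary $n$ and $m$ is raised in [RS].

### New results

**Theorem A.** *The following failures occur for every $S$ and $\mathcal E$.*

| Scheme | Singularities not rational (char. $0$) | Not Du Bois (char. $0$), not $F$-injective (every char. $p$) |
|---|---|---|
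| $C_d$ | $d\ge21$ | $d\ge22$ |
| $\operatorname{Quot}^d_S(\mathcal E)$, $r\ge10$ | $d\ge21$ | $d\ge22$ |
| $\operatorname{Quot}^d_S(\mathcal E)$, $r\ge2$ | $d\ge57$ | $d\ge58$ |
| $S^{[n,n+d]}$ | $d\ge21,\ n\ge210$ | $d\ge22,\ n\ge231$ |

*The same holds for the underlying reduced schemes. In characteristic zero, the commuting varieties of $\mathfrak{sp}_{2l}$ for $l\ge10$ and of $\mathfrak{so}_N$ for $N\ge25$ do not have rational singularities either.*

Thus Stark's conjecture fails in every rank $r\geq2$. The commuting variety is not $F$-pure for $d\ge22$. Only finitely many simple Lie algebras have a commuting variety with rational singularities, so the rationality asserted in the preprint [CZ] cannot hold in general. We do not claim that the bounds are optimal.

Let $H_j$ be the Hilbert scheme of ideals of colength $j$ in $R$. For $n,d\ge1$ and $m=n+d$, let
$$H_{n,m}=(\mathbb A^2)^{[n,m]}=\{(J,I)\in H_n\times H_m: I\subset J\}.$$
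Let $\mathcal M_{n,d}\to H_{n,m}$ be the principal $GL_d$-bundle of bases of $J/I$.

**Theorem B.** *In every characteristic, the cokernel morphism $\mathcal M_{n,d}\to C_d$ is smooth. It is surjective if $n\ge\binom d2$.*

**Theorem C.** *Suppose $\operatorname{char}k=0$.*

1. *Every $S^{[n,m]}$ is reduced, normal and Cohen–Macaulay.*
2. *The variety $\widehat C_d$ is normal and Gorenstein.*
3. *The canonical module of $k[C_d]$ is minimally generated by $\frac1{d+1}\binom{2d}{d}$ homogeneous $GL_d$-invariant elements.*

Part 1 also follows from Theorem B and [SY], and by that route it holds for $p>m-n$ too. Our proof of Theorem C does not use [SY]. Together with Theorem B, it recovers their theorem for $\mathfrak{gl}_d$ in characteristic zero.

### Method

The starting point is an idea of Bobiński and Zwara [BZ, §§3–4], who build on a construction of Bongartz. They replace a module variety by a variety of homomorphisms, and pass between a monomorphism and its cokernel by choosing bases. This lets them transport irreducibility for modules over $k[x]/(x^m)$.

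We apply the idea to $k[x,y]$ and transport singularities. Presenting a module as the cokernel of a monomorphism $I\to J$ gives Theorems B and C. Presenting it as the cokernel of a monomorphism into $R^r$ gives a chart on which a canonical form visibly has a pole, and this gives Theorem A.

The forms of §2 follow Ginzburg [G]. The use of the degree of an alternating polynomial along the small diagonal is inspired by Scala's work on the isospectral Hilbert scheme [Sc].

### Conventions

Each of the properties reduced, normal, Cohen–Macaulay, rational, Du Bois and $F$-injective is open. For a smooth morphism $f$, it holds at $z$ if and only if it holds at $f(z)$ (see [DM] for $F$-injectivity). By Artin approximation, it therefore depends only on the completed local ring.

The completed local rings of our Quot and nested Hilbert schemes depend only on the completion of $S$ along the finite support. So we may assume $S=\mathbb A^2$ and $\mathcal E=\mathcal O^r$. We write $\doteq$ for equality up to a nonzero constant.

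## 2. Canonical forms on the commuting scheme

Let $C^x\subset C_d$ be the open subscheme where $X$ is regular, meaning that it has a cyclic vector. There $Y=\sum_{j<d}c_jX^j$ uniquely, so $C^x\cong\mathfrak{gl}_d^{\rm reg}\times\mathbb A^d$ is smooth. Define $C^y$ symmetrically and put $C^\circ=C^x\cup C^y$.

**Lemma 2.1.** *The complement of $C^\circ$ has codimension at least two.*

*Proof.* Stratify $\mathfrak{gl}_d$ by Jordan type, letting the eigenvalues vary. If a stratum has $j$ distinct eigenvalues, its preimage under $(X,Y)\mapsto X$ has dimension $d^2+j$.

The only nonregular stratum with $j\ge d-1$ consists of the diagonalizable matrices with exactly one double eigenvalue. Its preimage is irreducible and contains a pair with $Y$ regular. ∎

Let $G=GL_d$, let $T$ be the diagonal torus, and let $\nu$ be an invariant volume form on $G/T$. For $\mathbf q=(q_1,\dots,q_d)\in\mathbb A^{2d}$ with $q_i=(x_i,y_i)$, put $\mathbf x=\operatorname{diag}(x_i)$ and $\mathbf y=\operatorname{diag}(y_i)$. Let $V(\mathbf x)$ be the Vandermonde determinant. Define
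$$\phi:G/T\times\mathbb A^{2d}\to C_d,\qquad (hT,\mathbf q)\mapsto(h\mathbf xh^{-1},h\mathbf yh^{-1}),$$
and put $\Omega=\nu\wedge \mathrm d\mathbf q$.

Since $[E_{ij},\mathbf x]=(x_j-x_i)E_{ij}$, the standard volume form $\mathrm dX$ pulls back to a nonzero constant times $V(\mathbf x)^2\,\nu\wedge\mathrm d\mathbf x$. The substitution $y_i=\sum_jc_jx_i^j$ has Jacobian $V(\mathbf x)$. Hence the volume form $\omega_x=\mathrm dX\wedge\mathrm dc$ on $C^x$, suitably scaled, satisfies
$$\phi^*\omega_x=V(\mathbf x)\,\Omega. \tag{1}$$
In particular, $\phi$ is dominant and generically étale.

**Lemma 2.2.** *Let $f_1,\dots,f_d\in R$ and $\Delta=\det(f_j(q_i))$. There is a regular top form $\sigma_\Delta$ on $C^\circ$ with $\phi^*\sigma_\Delta=\Delta\,\Omega$.*

*Proof.* On $C^x$ write $f_j(X,Y)=\sum_{i<d}b_{ij}X^i$ with regular functions $b_{ij}$. Then $\Delta=V(\mathbf x)\,\phi^*\det(b_{ij})$. By (1), the form $\det(b_{ij})\,\omega_x$ pulls back to $\Delta\Omega$.

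The same construction works on $C^y$. The two forms agree on the overlap because they have the same pullback. ∎

## 3. From monomorphisms to cokernels

We use the Hilbert–Burch theorem [BH, Theorem 1.4.17]. Let $B$ be a noetherian ring. If an ideal $J$ has a resolution
$$0\to B^s\xrightarrow{M}B^{s+1}\to J\to0,$$
then $J$ is a nonzerodivisor times the ideal $I_s(M)$ of maximal minors. Conversely, if $I_s(M)$ has grade at least two, then $M$ and its signed maximal minors give such a resolution of $I_s(M)$. Deforming an ideal by deforming $M$ is a classical device of Schaps.

**Proof of Theorem B.** We verify the infinitesimal lifting criterion. Let $A'\to A$ be a surjection of artinian local $k$-algebras with residue field $k$, and write $R_A=R\otimes A$. We are given an $A$-point $I\subset J\subset R_A$ with a basis of $F=J/I$. We are also given an $R_{A'}$-module structure $F'$ on $(A')^d$ lifting $F$.

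Choose a surjection $R_A^{s+1}\to J$. Its kernel is $A$-flat. Modulo the maximal ideal of $A$, the kernel is a projective, hence free, $R$-module of rank $s$. So the kernel is free, and $J$ has a Hilbert–Burch matrix $M$. The nonzerodivisor in the theorem is a unit, because $R_A/J$ has finite support. We may therefore take the surjection to be given by the signed minors of $M$.

Let $\theta:R_A^{s+1}\to J\to F$ be the composite. Lift it to $\theta':R_{A'}^{s+1}\to F'$, which is surjective by Nakayama's lemma. With $\mathfrak a=\ker(A'\to A)$, the map $\mathfrak aR_{A'}^{s+1}\to\mathfrak aF'$ is surjective. Hence so is $\ker\theta'\to\ker\theta$. We can thus lift $M$, column by column, to a matrix $M'$ with $\theta'M'=0$.

The ideal $J'=I_s(M')$ has the same zero set as $J$, so it has grade two. Hence $J'=\operatorname{coker}M'$. The Hilbert–Burch resolution of $R_{A'}/J'$ stays exact after applying $\otimes_{A'}k$, so $R_{A'}/J'$ is $A'$-flat.

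Now $\theta'$ induces a surjection $J'\to F'$. Let $I'$ be its kernel. Then $R_{A'}/I'$ is flat, being an extension of $R_{A'}/J'$ by $F'$. The pair $I'\subset J'$ with $J'/I'\cong F'$ is the required lift. This proves smoothness.

The image is open and is stable under $(X,Y)\mapsto(tX,tY)$ for $t\neq0$. So it is all of $C_d$ as soon as it contains $(0,0)$. Let $\mathfrak m=(x,y)$, and let $K$ be the ideal of $n-\binom d2$ distinct points away from the origin. The pair $\mathfrak m^d\cap K\subset\mathfrak m^{d-1}\cap K$ maps to $(0,0)$. ∎

We will need the following consequence, proved over $\mathbb C$ in [GRS].

**Corollary 3.1.** *The scheme $H_{n,m}$ is irreducible of dimension $2m$.*

*Proof.* By Theorem B, the open set $H'$ where $x$ has distinct eigenvalues on $J/I$ is smooth and dense. Ordering the support of $J/I$ gives a cover of $H'$. This cover is proper over $H_n\times\{\mathbf q:V(\mathbf x)\ne0\}$, and its fibres $\prod_i\mathbb P(J/\mathfrak m_{q_i}J)$ are nonempty and connected.

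So $H'$ is connected, hence irreducible. Pairs of reduced subschemes form a nonempty open subset of $H_{n,m}$ of dimension $2m$. ∎

## 4. Proof of Theorem A

### 4.1. A criterion

**Lemma 4.1.** *Let $W$ be an irreducible scheme of finite type over $k$, and let $W^\circ$ be a smooth open subset whose complement has codimension at least two. Let $\sigma\ne0$ be a regular top form on $W^\circ$. Let $\psi:N\to W$ be a dominant, generically étale morphism from a smooth variety, and let $E\subset N$ be a prime divisor. Put*
$$a(\sigma)=1+\operatorname{ord}_E\psi^*\sigma .$$
*Then the following hold at every point of $\psi(E)$.*

1. *If $\operatorname{char}k=0$ and $a(\sigma)\le0$, then $W$ does not have a rational singularity.*
2. *If $\operatorname{char}k=0$, $W$ is normal and Cohen–Macaulay, and $a(\sigma)<0$, then $W$ is not Du Bois.*
3. *If $\operatorname{char}k=p>0$ and $a(\sigma)<0$, then $W$ is not $F$-injective.*

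*Proof.* Suppose the property holds at a point of $\psi(E)$. After shrinking $W$ and $N$, we may assume that $W$ is affine and has the property everywhere. The canonical module satisfies Serre's condition $S_2$, so $\Gamma(W,\omega_W)=\Gamma(W^\circ,\omega_{W^\circ})$.

In characteristic zero, take a log resolution $\pi:W'\to W$ with reduced exceptional divisor $D$. By properness, $\psi$ lifts to $W'$ near the generic point of $E$.

If the singularities are rational, then $\pi_*\omega_{W'}=\omega_W$ by Kempf's criterion. So $\psi^*\sigma$ is regular along $E$, and $a(\sigma)\ge1$.

If $W$ is normal, Cohen–Macaulay and Du Bois, then $\pi_*\omega_{W'}(D)=\omega_W$ by the main theorem of [KSS]. The pullback of a logarithmic form has at most a simple pole, so $a(\sigma)\ge0$.

In characteristic $p$, $F$-injectivity and local duality imply that the trace of Frobenius $\kappa:F_*\omega_W\to\omega_W$ is surjective. On $W^\circ$ this is the Cartier operator, which commutes with étale pullback. In local coordinates $t_j$, it sends $t^{\mathbf i}\bigwedge_j \mathrm dt_j/t_j$ to $t^{\mathbf i/p}\bigwedge_j\mathrm dt_j/t_j$ if $p$ divides $\mathbf i$, and to zero otherwise. Applying this at a general point of $E$ gives $a(\kappa\tau)\ge a(\tau)/p$ for every $\tau$.

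The function $a$ has a minimum $a_0$ on the finitely generated module $\Gamma(W,\omega_W)$. Surjectivity of $\kappa$ gives $a_0\ge a_0/p$, so $a_0\ge0$. ∎

### 4.2. The divisor

Fix $d\geq2$ and $1\le r\le d$. List the monomial vectors $x^iy^je_l$ of $R^r$ by nondecreasing degree, beginning with $e_1,\dots,e_r$. Let $b_1,\dots,b_d$ be the first $d$ of them, with degrees $\epsilon_1\le\dots\le\epsilon_d$. Put
$$\delta_r(d)=\sum_{j=1}^d\epsilon_j,\qquad a(r,d)=2d-2+\delta_1(d)-r\,\delta_r(d).$$

Let $W=C_d\times\operatorname{Mat}_{d\times r}$. This is the scheme of $d$-dimensional modules $F$ together with a homomorphism $v:R^r\to F$. Let $\Delta$ be the determinant of Lemma 2.2 formed from the first $d$ monomials of $R$. Put $\sigma=\sigma_\Delta\wedge\mathrm dv$, a regular top form on $W^\circ=C^\circ\times\operatorname{Mat}_{d\times r}$.

**Proposition 4.2.** *There are $\psi:N\to W$ and $E$ as in Lemma 4.1 such that $a(\sigma)=a(r,d)$ and $v$ is surjective at every point of $\psi(N)$.*

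*Proof.* **Step 1: a parametrization.** Let $\mathbf 1$ be the column of ones. Define
$$\chi:G\times\mathbb A^{2d}\times\operatorname{Mat}_{d\times(r-1)}\to W,\qquad (h,\mathbf q,w)\mapsto\big(h\mathbf xh^{-1},\,h\mathbf yh^{-1},\,h[\mathbf 1|w]\big).$$
Let $\mu$ be a bi-invariant volume form on $G$. Then $\nu\wedge\mathrm d(h\mathbf 1)\doteq\det(h)\,\mu$, since both sides transform by the determinant under left translation and are nonzero at the identity. Each further column of $v$ contributes another factor $\det h$. Thus
$$\chi^*\sigma\doteq\Delta(\mathbf q)\,\det(h)^r\,\mu\wedge\mathrm d\mathbf q\wedge\mathrm dw. \tag{2}$$

**Step 2: a change of basis.** The triple $(\mathbf x,\mathbf y,[\mathbf 1|w])$ defines a homomorphism $R^r\to k^d$. Let $g(\mathbf q,w)$ be the matrix whose $j$-th column is the image of $b_j$. Its $i$-th row consists of $d$ distinct monomials evaluated at $q_i$ and the $i$-th row of $w$. So $\det g$ is a nonzero polynomial. It is homogeneous of degree $\delta_r(d)$ in $\mathbf q$.

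A simultaneous translation of the $q_i$ changes the $b_j$ by a unitriangular matrix, so it fixes $\det g$. Hence $\det g$ does not vanish identically when $\mathbf q$ is restricted to
$$\Xi=\{\xi\in\mathbb A^{2d}:\ \xi_1=(0,0),\ \xi_2\in\{1\}\times\mathbb A^1\}\cong\mathbb A^{2d-3}.$$
All of this also applies to $\Delta$, which is $\det g$ in the case $r=1$.

Let $N$ be the smooth variety of tuples
$$(u,z,t,\xi,w)\in G\times\mathbb A^2\times\mathbb A^1\times\Xi\times\operatorname{Mat}_{d\times(r-1)}\quad\text{with}\quad\det g(\xi,w)\ne0,$$
and let $E=\{t=0\}$. Note that $\dim N=d^2+d+dr=\dim W$. For $t\ne0$, define $\psi=\chi(h,\mathbf q,w)$, where
$$q_i=z+t\xi_i,\qquad h=u\,g(t\xi,w)^{-1}.$$

**Step 3: $\psi$ extends across $E$.** We have $g(t\xi,w)=g(\xi,w)\operatorname{diag}(t^{\epsilon_j})$. Let $(A_{ij})$ be the matrix of $x$ on the module defined by $\xi$, in the basis given by the columns of $g(\xi,w)$. Writing $z=(z_1,z_2)$, we get
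$$h\mathbf xh^{-1}=z_1\,\mathrm{Id}+u\,\big(t^{1+\epsilon_j-\epsilon_i}A_{ij}\big)_{ij}\,u^{-1}.$$
Suppose $\epsilon_i>\epsilon_j+1$. Then $xb_j$ has degree less than $\epsilon_i$, so it is one of the chosen monomial vectors and differs from $b_i$. Hence $A_{ij}=0$. So no negative power of $t$ occurs. The same argument applies to $h\mathbf yh^{-1}$.

The matrix $h[\mathbf 1|w]$ consists of the first $r$ columns of $u$. Therefore $\psi$ is a morphism on all of $N$.

The homomorphism $v$ sends $b_j(x-z_1,y-z_2)$ to the $j$-th column of $u$. This identity holds for $t\neq0$, hence everywhere. So $v$ is surjective.

**Step 4: the order along $E$.** We have
$$\mathrm d\mathbf q\doteq t^{2d-3}\,\mathrm dz\wedge\mathrm dt\wedge\mathrm d\xi,\qquad \Delta(\mathbf q)=t^{\delta_1(d)}\Delta(\xi),\qquad\det h=\frac{t^{-\delta_r(d)}\det u}{\det g(\xi,w)}.$$
By (2) and the right invariance of $\mu$,
$$\psi^*\sigma\doteq t^{\,a(r,d)-1}\,\frac{\Delta(\xi)\det(u)^r}{\det g(\xi,w)^r}\;\mu(u)\wedge\mathrm dz\wedge\mathrm dt\wedge\mathrm d\xi\wedge\mathrm dw .$$
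This form is nonzero, so $\psi$ is dominant and generically étale. Its order along $E$ is $a(r,d)-1$. ∎

### 4.3. The table in Theorem A

The module $R^r$ has $r(j+1)$ monomial vectors of degree $j$. This gives the following values.

| $r$ | $d$ | $2d-2$ | $\delta_1(d)$ | $\delta_r(d)$ | $a(r,d)$ |
|---|---|---|---|---|---|
| 10 | 21 | 40 | 70 | 11 | $0$ |
| 10 | 22 | 42 | 76 | 12 | $-2$ |
| 2 | 57 | 112 | 350 | 231 | $0$ |
| 2 | 58 | 114 | 360 | 238 | $-2$ |

Apply Lemma 4.1 to $W$, or to $W_{\rm red}$. For part 2 of the lemma we need $C_d$ to be normal and Cohen–Macaulay in characteristic zero. This holds by [SY], or by §5, which does not use the present section.

For each row we obtain a module $F$ of length $d$, generated by $r$ elements, at which $C_d$ fails the relevant property. Call such a module *bad*.

If $F$ is bad and $q\notin\operatorname{supp}F$, then $F\oplus k_q$ is bad and is still generated by $r$ elements. Indeed, a deformation over an artinian ring decomposes according to support. So the map $GL_{d+1}\times C_d\times C_1\to C_{d+1}$, given by conjugating a direct sum, is smooth where the supports are disjoint. This proves the claims about $C_d$.

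The open subscheme of $C_d\times\operatorname{Mat}_{d\times r}$ where $v$ is surjective is a principal $G$-bundle over $\operatorname{Quot}^d_{\mathbb A^2}(\mathcal O^r)$. So the Quot scheme fails the property at every quotient $R^r\to F$ with $F$ bad. A module generated by $r$ elements is also a quotient of $R^{r'}$ for every $r'\ge r$. This proves the claims about Quot schemes.

Finally, $\binom{21}2=210$ and $\binom{22}2=231$. By Theorem B, a bad module of length $21$ (respectively $22$) has the form $J/I$, with $J$ of any prescribed colength $n\geq210$ (respectively $n\geq231$). Intersecting $I$ with the ideals of further points gives bad cokernels of all larger lengths. The smoothness in Theorem B now proves the claims about nested Hilbert schemes.

### 4.4. The other classical types

Let $\operatorname{char}k=0$. Let $G$ now be a simple group of rank $l$, with Lie algebra $\mathfrak g$, maximal torus $T$, Cartan subalgebra $\mathfrak t$, and opposite maximal unipotent subgroups $U$ and $U^-$. The commuting variety is irreducible [Ri].

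The constructions of §2 carry over as follows. By Kostant [Ko], the gradients $\nabla P_i(X)$ of the basic invariants form a basis of the centralizer of any regular $X$. So $C^x\cong\mathfrak g^{\rm reg}\times\mathbb A^l$ via $Y=\sum c_i\nabla P_i(X)$.

In Lemma 2.1, use the stratification by decomposition classes. The preimage of a class has dimension $\dim\mathfrak g+j$, where $j$ is the dimension of the centre of the centralizer of the semisimple part. The nonregular classes with $j\ge l-1$ are semisimple. Each has an irreducible preimage meeting $C^y$, so the lemma holds.

Formula (1) holds with $V$ the product of the positive roots, which is the Jacobian of the $P_i|_{\mathfrak t}$ up to a constant. Let $\Delta\in k[\mathfrak t\oplus\mathfrak t]$ be nonzero, homogeneous and anti-invariant under the Weyl group. Then $\Delta(\mathbf x,\sum c_i\nabla P_i(\mathbf x))$ is anti-invariant in $\mathbf x$. It is therefore $V(\mathbf x)$ times a polynomial in the $P_i(\mathbf x)$ and the $c_i$. As in Lemma 2.2, $\Delta\Omega$ descends to a regular form $\sigma$ on $C^\circ$.

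In types $B_l$, $C_l$ and $D_l$, take the cocharacter $\lambda=(1,\dots,1)$ in the standard coordinates. Then $\langle\alpha,\lambda\rangle\le2$ for all roots $\alpha$. Let $\Xi\subset\mathfrak t\oplus\mathfrak t$ be an affine hyperplane not containing $0$. On $U^-\times U\times\mathbb A^1\times\Xi$ define
$$\psi(u^-,u,t,\xi)=\operatorname{Ad}\big(u^-\lambda(t)^{-1}u\lambda(t)\big)(t^2\xi)=\operatorname{Ad}(u^-)\,t^2\operatorname{Ad}(\lambda(t)^{-1})\operatorname{Ad}(u)\xi .$$
The last expression is regular at $t=0$.

On the open affine space $U^-\times U\subset G/T$, the form $\nu$ is a product of invariant volume forms. Conjugation by $\lambda(t)^{-1}$ multiplies the form on $U$ by $t^{-\langle2\rho,\lambda\rangle}$, where $2\rho$ is the sum of the positive roots. The map $(t,\xi)\mapsto t^2\xi$ has Jacobian a constant times $t^{4l-1}$. So along $t=0$,
$$a(\sigma)=4l+2\deg\Delta-\langle2\rho,\lambda\rangle .$$
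Here $\langle2\rho,\lambda\rangle$ equals $l^2$, $l(l+1)$ and $l(l-1)$ in types $B_l$, $C_l$ and $D_l$ respectively.

Take $\Delta=\det(f_j(q_i))$. In types $B$ and $C$ let the $f_j$ be the first $l$ monomials of odd degree, and in type $D$ the first $l$ monomials of even degree. For types $B_{12}$, $C_{10}$ and $D_{13}$ we get $\deg\Delta=44,\,34,\,50$, and hence $a(\sigma)=-8,\,-2,\,-4$.

In both lists the $l$-th monomial has degree less than $2\sqrt l$. So passing from $l-1$ to $l$ changes $a(\sigma)$ by less than $4+4\sqrt l-2(l-1)$, which is negative for $l\ge11$. Lemma 4.1 completes the proof of Theorem A. ∎

## 5. Proof of Theorem C

For $S=\mathbb A^2$ all the schemes are defined over $\mathbb Q$, so we may take $k=\mathbb C$. Write $R_j=R^{\otimes j}$ and let $\mathfrak S_j$ be the symmetric group.

### 5.1. The isospectral Hilbert scheme

Let $\widehat H_j\subset H_j\times\mathbb A^{2j}$ be the reduced scheme of ideals together with an ordering of their support, counted with multiplicity. We use two theorems.

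* **Haiman [H1].** The variety $\widehat H_j$ is irreducible and Gorenstein. Hence the pushforward $P_j$ of its structure sheaf to the smooth variety $H_j$ is a vector bundle, whose fibres are the regular representation of $\mathfrak S_j$.
* **Briançon [Br].** The subschemes of length $j$ supported at a given point form an irreducible variety of dimension $j-1$, in which the curvilinear subschemes are dense.

Let $U_j\subset H_j$ be the open set where $x$ generates $R/I$. There $I=(f(x),\,y-\beta(x))$, with $f$ monic of degree $j$ and $\deg\beta<j$. Over $U_j$, the variety $\widehat H_j$ is the affine space whose coordinates are $x_1,\dots,x_j$ and the coefficients of $\beta$, with $f=\prod(x-x_i)$ and $y_i=\beta(x_i)$.

Let $L_j=P_j^{\rm sgn}$ be the sign-isotypic summand, which is a line bundle. The next lemma is implicit in [H1].

**Lemma 5.1.** *Multiplication followed by projection is a perfect pairing $P_j\otimes P_j\to L_j$. Hence, after any base change, an ideal of $P_j$ whose projection to $L_j$ vanishes is zero.*

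*Proof.* Since $\widehat H_j$ is Gorenstein, $\mathcal Hom(P_j,L_j)$ is an invertible $P_j$-module. We must show that the projection generates it.

Over $U_j$ this is the classical fact that $(f,g)\mapsto\operatorname{Alt}(fg)/V$ is a perfect pairing on $\mathbb C[x_1,\dots,x_j]$ over the symmetric polynomials. The same holds with $y$ in place of $x$. The frame bundle of $H_j$ is smooth over $C_j$, so by Lemma 2.1 these two open sets cover $H_j$ up to codimension two. A section of a line bundle that is nonvanishing outside codimension two vanishes nowhere. ∎

### 5.2. A Cohen–Macaulay sheaf on the nested Hilbert scheme

Put $H=H_{n,m}$ and
$$Z=\widehat H_n\times_{\mathbb A^{2n}}\widehat H_m,$$
where $\widehat H_m$ maps to $\mathbb A^{2n}$ by its first $n$ points. The group $\mathfrak S_n$ acts diagonally, and $\mathfrak S_d$ permutes the last $d$ points. The projection $\pi:Z\to H_n\times H_m$ is finite. Omitting pullbacks from the notation, define
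$$\mathcal F=(\pi_*\mathcal O_Z)^{\rm sgn}=(P_n\otimes_{\mathcal O\otimes R_n}P_m)^{\rm sgn},$$
where the sign refers to $\mathfrak S_n$.

**Lemma 5.2.** *The scheme $Z$ is Cohen–Macaulay of pure dimension $2m$. At the general point of each component, both ideals are curvilinear.*

*Proof.* Stratify $\mathbb A^{2m}$ by the pattern of coincidences among the points. Consider a stratum with $s$ distinct points, of multiplicities $m_i$, where $n_i\le m_i$ of the $m_i$ indices are among the first $n$. By Briançon's theorem, its preimage in $Z$ has dimension
$$2s+\sum_i(m_i-1)+\sum_i\max(n_i-1,0)\ \le\ 2s+2\sum_i(m_i-1)=2m .$$
The locus where one of the ideals is not curvilinear has smaller dimension.

On the other hand, $Z$ is defined by $2n$ equations in the Cohen–Macaulay variety $\widehat H_n\times\widehat H_m$ of dimension $2n+2m$. Both claims follow. ∎

Being a direct summand of $\pi_*\mathcal O_Z$, the sheaf $\mathcal F$ is Cohen–Macaulay of pure dimension $2m$. Its associated points are images of generic points of $Z$.

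**Lemma 5.3.** *The support of $\mathcal F$ is contained in $H$.*

*Proof.* A general linear form generates the coordinate ring of a finite curvilinear subscheme. By Lemma 5.2 and a linear change of coordinates, it therefore suffices to work over $U_n\times U_m$.

Write $J=(f,\,y-\alpha)$ and $I=(g,\,y-\beta)$. On $Z$ we have
$$f=\prod_{i\le n}(x-x_i),\qquad g=\prod_{i\le m}(x-x_i),\qquad\alpha(x_i)=\beta(x_i)\quad(i\le n).$$
In particular $f$ divides $g$.

Let $\sum_{j<n}c_jx^j$ be the remainder of $\alpha-\beta$ modulo $f$. It vanishes at $x_1,\dots,x_n$, so Cramer's rule gives $c_j\,V(x_1,\dots,x_n)=0$ on $Z$.

The coordinate ring of this part of $Z$ is generated by $x_1,\dots,x_n$ and by $\mathfrak S_n$-invariant functions. So every anti-invariant function is a multiple of $V(x_1,\dots,x_n)$, and the $c_j$ annihilate $\mathcal F$. On the support of $\mathcal F$, then, $f$ divides both $g$ and $\alpha-\beta$. This means $I\subset J$. ∎

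Let $R_d$ be the ring of functions of the last $d$ points. Since $P_m$ is a quotient of $\mathcal O\otimes R_n\otimes R_d$, the map $P_n\otimes R_d\to\pi_*\mathcal O_Z$ is surjective. Taking sign components gives a surjection $L_n\otimes R_d\to\mathcal F$. Therefore $\mathcal F\otimes L_n^{-1}$ is the pushforward of the structure sheaf of an $\mathfrak S_d$-stable closed subscheme
$$\widehat H\subset H_n\times H_m\times\mathbb A^{2d}.$$
This subscheme is finite over $H_n\times H_m$ and is Cohen–Macaulay of pure dimension $2m$.

**Lemma 5.4.** *The scheme $\widehat H$ is integral. Its points are the triples $(J,I,\mathbf q)$ with $I\subset J$ and $\mathbf q$ an ordering of the support of $J/I$, counted with multiplicity.*

*Proof.* By Lemma 5.3 and Corollary 3.1, every component of $\widehat H$ dominates $H$.

Over the locus where $R/I$ and $R/J$ are reduced, $Z$ is the space of $m$ distinct ordered points. There $\mathfrak S_n$ acts freely and $\mathcal F$ is a line bundle on $Z/\mathfrak S_n$, so $\widehat H=Z/\mathfrak S_n$. Thus $\widehat H$ is irreducible and generically reduced. Being Cohen–Macaulay, it is reduced.

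The stated condition on triples is closed and holds generically, so it holds on $\widehat H$. Every such triple occurs, because $\widehat H$ is $\mathfrak S_d$-stable and surjects onto $H$. ∎

### 5.3. Proof of part 1

We show that $H=\widehat H/\mathfrak S_d$ as schemes. Put $Q=P_m^{\mathfrak S_d}$.

By Weyl's theorem, $R_d^{\mathfrak S_d}$ is generated by the power sums $\sum_{i>n}x_i^ay_i^b$. In $P_m$, each of these is the difference of a function on $H_m$ and an element of $R_n$. So $\mathcal O\otimes R_n\to Q$ is surjective. Consequently
$$L_n\to\mathcal F^{\mathfrak S_d}=(P_n\otimes_{\mathcal O\otimes R_n}Q)^{\rm sgn}$$
is surjective. This says that $\widehat H/\mathfrak S_d$ is a closed subscheme of $H_n\times H_m$. By Lemma 5.4 it is $H_{\rm red}$, and
$$\mathcal F^{\mathfrak S_d}=L_n|_{H_{\rm red}}. \tag{3}$$

It remains to prove that $H$ is reduced. Let $B_j$ be the tautological bundle of algebras on $H_j$, with fibres $R/I$. On the reduced scheme $\widehat H_j$, each marked point lies in the universal subscheme. So we have surjections of $R_n$-algebras
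$$B_n^{\otimes n}\to P_n,\qquad B_m^{\otimes n}\to Q .$$
Let $\mathcal K$ be the kernel of the second. The sign component of $B_m^{\otimes n}$ has rank $\binom mn$. So does that of $Q$, since the fibres of $P_m$ are regular representations. A surjection of vector bundles of equal rank is an isomorphism, so $\mathcal K^{\rm sgn}=0$.

On the scheme $H$ there is a surjection $B_m|_H\to B_n|_H$, and hence a surjection $B_m^{\otimes n}|_H\to P_n|_H$. The image of $\mathcal K|_H$ is an $\mathfrak S_n$-stable ideal with zero sign component. It vanishes by Lemma 5.1.

Thus $P_n|_H$ is a quotient of $Q|_H$, compatibly with the surjections from $\mathcal O_H\otimes R_n$ onto both. Their tensor product over $\mathcal O_H\otimes R_n$ is therefore $P_n|_H$, which gives
$$\mathcal F^{\mathfrak S_d}|_H=L_n|_H .$$
By (3), the nilradical of $\mathcal O_H$ annihilates this line bundle. So $H$ is reduced and equals $\widehat H/\mathfrak S_d$.

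It follows that $H$ is Cohen–Macaulay. It is smooth in codimension one by Theorem B and Lemma 2.1, so it is normal. This proves part 1. Taking $n\ge\binom d2$ in Theorem B shows that $C_d$ is normal and Cohen–Macaulay as well.

### 5.4. Proof of part 2

Take $n\ge\binom d2$. The schemes $\mathcal M_{n,d}\times_H\widehat H$ and $\mathcal M_{n,d}\times_{C_d}\widehat C_d$ are smooth over $\widehat H$ and $\widehat C_d$ respectively, so both are reduced. By Lemma 5.4 they have the same points in $\mathcal M_{n,d}\times\mathbb A^{2d}$, so they are equal. This scheme is irreducible and Cohen–Macaulay, and it maps smoothly onto $\widehat C_d$. Hence $\widehat C_d$ is irreducible and Cohen–Macaulay.

Over $C^x$, the map $\widehat C_d\to C_d$ is the base change of $\mathbb A^d\to\mathbb A^d/\mathfrak S_d$ along the smooth map given by the characteristic polynomial of $X$. So $\widehat C_d$ is smooth there, and the ramification divisor is $V(\mathbf x)=0$. The same holds over $C^y$. By Lemma 2.1 and Serre's criterion, $\widehat C_d$ is normal.

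The map $\phi$ lifts to a birational morphism to $\widehat C_d$, so we may regard $\Omega$ as a rational form on $\widehat C_d$. By (1), it is regular and nowhere zero over $C^x$, and likewise over $C^y$. So $\Omega$ freely generates the canonical module, and $\widehat C_d$ is Gorenstein.

### 5.5. Proof of part 3

Since $C_d$ is normal, $C_d=\widehat C_d/\mathfrak S_d$. Its canonical module $\omega$ therefore consists of the $\mathfrak S_d$-invariant canonical forms on $\widehat C_d$. By (1), $\Omega$ is anti-invariant. Put $\mathcal A=R_d^{\rm sgn}$. Since $\mathbb C[\widehat C_d]$ is a quotient of $\mathbb C[C_d]\otimes R_d$, we get
$$\omega=\mathbb C[\widehat C_d]^{\rm sgn}\,\Omega=\mathbb C[C_d]\cdot\mathcal A\,\Omega .$$
In other words, the $GL_d$-invariant forms $\sigma_\Delta$ of Lemma 2.2 generate $\omega$.

Let $\mathfrak n\subset\mathbb C[C_d]$ and $\mathfrak n_0\subset R_d^{\mathfrak S_d}$ be the homogeneous maximal ideals. Pullback by $\phi$ identifies $\mathfrak n^{GL_d}$ with $\mathfrak n_0$, because traces of monomials give the power sums. Applying the Reynolds operator of $GL_d$ gives $\mathcal A\Omega\cap\mathfrak n\omega=\mathfrak n_0\mathcal A\Omega$. Hence
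$$\omega/\mathfrak n\omega\cong\mathcal A/\mathfrak n_0\mathcal A .$$
The right side is the sign component of the diagonal coinvariant ring $R_d/\mathfrak n_0R_d$. By Haiman [H2], its dimension is $\frac1{d+1}\binom{2d}d$. ∎
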